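\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Wave Fronts and a Gaussian Lower Bound for the Fourth Moment of Billiard Eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Berry's random wave conjecture predicts that the normalized fourth moment of the eigenfunctions of a chaotic billiard tends to the Gaussian value $3$. We prove the lower bound in this prediction, with no exceptional subsequence, for the real Dirichlet eigenfunctions of every dispersing billiard and of every Sinai billiard with finite horizon. The same bound holds in every smooth convex domain with positive curvature. We also give a necessary and sufficient condition for the value $3$ to be reached, in terms of equidistribution down to the scale of the wavelength. In the stadium, only concentration on bouncing ball orbits can push the fourth moment below $3$. The proof shows that any deficit is carried by a rectifiable family of rays which is invariant and never focuses, and that curved walls leave no room for such a family. The matching upper bound remains open.
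\end{abstract}

\section{Introduction}

The subject of this paper is the fourth moment of Laplace eigenfunctions in planar domains, in the limit of large frequency. The question comes from the random wave model of quantum chaos, according to which these functions should take Gaussian values when the billiard in the domain is chaotic. Section \ref{ss:frame} fixes the notation and describes the results. Section \ref{ss:phys} explains the physical background and what was known.

\subsection{General framework and outline of the main results}\label{ss:frame}

Let $\Omega\subset\R^2$ be a bounded, piecewise smooth domain of area $|\Omega|$. We consider real functions $u_j$, extended by zero outside $\Omega$, such that
\[
-\Delta u_j=\lambda_j^2u_j\ \text{ in }\Omega,\qquad u_j|_{\partial\Omega}=0,\qquad \int_\Omega u_j^2=1,\qquad \lambda_j\to\infty .
\]
The \textsl{kurtosis} of $u_j$ is
\[
K_j=|\Omega|\int_\Omega u_j^4 .
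\]
H\"older's inequality gives $K_j\ge1$, and the random wave model predicts $K_j\to3$. We shall compare $K_j$ with the fluctuations of the local mass. Put
\[
W_j^r(x)=\frac1{\pi r^2}\int_{B(x,r)}u_j^2,\qquad
V_j(r)=|\Omega|\int_\Omega\Big(W_j^r-\frac1{|\Omega|}\Big)^2 .
\]
Radii $r_j$ are called \textsl{admissible} if $r_j\to0$ and $\lambda_jr_j\to\infty$. They may therefore exceed the wavelength by an arbitrarily slowly growing factor.

Suppose that the curvature of $\partial\Omega$ does not change sign. Let $\Omega_\flat$ be the region swept by the billiard trajectories that are reflected only at points of zero curvature. We obtain the following results.

\smallskip
\noindent(\textbf{I}) If $|\Omega_\flat|=0$, then \textsl{every} sequence of eigenfunctions satisfies
\[
\liminf_{j\to\infty}K_j\ge3
\]
(Theorem \ref{t:main}). This covers dispersing billiards, Sinai billiards with finite horizon, and smooth convex domains with positive curvature.

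\smallskip
\noindent(\textbf{II}) In the same domains, a sequence with bounded kurtosis satisfies $K_j\ge3+V_j(r_j)-o(1)$ for all admissible radii. Moreover, $K_j\to3$ if and only if $V_j(r_j)\to0$ for all admissible radii and no $L^4$ mass escapes to the boundary (Corollary \ref{c:iff}).

\smallskip
\noindent(\textbf{III}) In general, $\liminf K_j\ge3|\Omega|/(|\Omega|+|\Omega_\flat|)$. The bound $3$ holds for every sequence that does not concentrate on the trajectories defining $\Omega_\flat$ (Theorem \ref{t:flat}).

\smallskip
These results settle one half of the prediction $K_j\to3$. We do not prove that $\limsup K_j\le3$, or even that $K_j$ is bounded.

Several ingredients of the proof have classical sources. The fact that four unit vectors with zero sum form two opposite pairs is the basis of Zygmund's $L^4$ estimate on the torus \cite{Zy}. Our treatment of transversal waves is a form of compensated compactness \cite{Mu}. Besicovitch's projection theorem was applied to invariant measures of geodesic flows in \cite{HJJL}, and the link between $L^2$ projections and rectifiability is developed in \cite{MO,CT}. Fronts that never focus are central to Bialy's version of Hopf's theorem for convex billiards \cite{Bi}. Finally, (\textbf{II}) resembles the fourth moment theorem on Wiener chaos \cite{NP}: the fourth cumulant is asymptotically nonnegative, and its vanishing forces much more than the convergence of one number.

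\subsection{Physical motivations}\label{ss:phys}

Berry \cite{Be} proposed that an eigenfunction of a chaotic system looks locally like a superposition of many plane waves with independent phases. Billiards are the standard testing ground. The resulting Gaussian law was observed numerically for the stadium in \cite{MK}, and the first four moments were computed for another chaotic billiard in \cite{LR}. The fourth moment is known in physics as the inverse participation ratio, and is a common measure of localization.

Rigorous results are much weaker. The Gaussian fourth moment has been obtained for some arithmetic surfaces, by means of $L$-functions. This was done under the Lindel\"of hypothesis in \cite{BK}, and unconditionally for dihedral forms in \cite{HK}. Cubic moments on surfaces are studied in the recent paper \cite{WZ}. For domains with smooth boundary, the general upper bound is $K_j=O(\lambda_j^{2/3})$ \cite{SS}. We know of no earlier lower bound reaching the Gaussian value in a chaotic billiard.

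When the billiard is ergodic, a subsequence of density one equidistributes in phase space \cite{GL,ZZ}. Exceptional subsequences may exist, and in stadia they are related to bouncing ball orbits \cite{Ha,LZ}. In dispersing billiards it is not known in general which invariant measures arise as limits of eigenfunctions. Our argument does not need this information. It applies to every invariant measure whose projection on $\Omega$ has a square-integrable density. Invariant measures with uniform projection are investigated in \cite{Han}.

\subsection{Plan}

Section \ref{s:prelim} collects the facts we need about billiards and semiclassical measures. Section \ref{s:primer} reviews families of lines and Jacobi fields. In Section \ref{s:fourth} we compute the fourth moment up to a term measuring the presence of privileged directions. In Section \ref{s:fronts} we show that this term comes from wave fronts, and we determine which fronts can be invariant. Section \ref{s:appl} contains the main theorems, and examples showing the role of the hypotheses.

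\section{Preliminaries on billiard tables and semiclassical measures}\label{s:prelim}

\textbf{Definition A} (\textit{Tables}). A \textsl{table} is a bounded connected Lipschitz domain $\Omega\subset\R^2$ whose boundary is a finite union of compact $C^\infty$ arcs or closed curves, called \textsl{walls}. Walls meet only at their endpoints, called \textsl{corners}. We write $\kappa$ for the curvature of the walls, with the sign that makes it positive for a disc. The table has \textsl{curvature of one sign} if $\kappa\ge0$ on all walls, or if $\kappa\le0$ on all walls. No condition is placed on the angles at the corners.

\smallskip
\noindent\textbf{Definition B} (\textit{Regular and flat trajectories}). A unit speed billiard trajectory is \textsl{regular} on a compact time interval if, during that interval, it meets $\partial\Omega$ finitely many times, always transversally and away from the corners. We write $\Phi_t$ for the billiard flow along regular trajectories. A trajectory is \textsl{flat} if it is regular at all times and $\kappa=0$ at each of its collisions. The set of points of $\Omega\times\Sph$ on flat trajectories is denoted by $\mathcal F$, and its projection on $\Omega$ by $\Omega_\flat$.

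\smallskip
The next statement is standard. Parts (i) and (ii) are the basic properties of semiclassical measures of real eigenfunctions \cite[Ch.~5]{Zw}. Part (iii) is their invariance under free motion and transversal reflection; see \cite{GL}, \cite{Bu}, and, for piecewise smooth boundaries, \cite{ZZ} and \cite[Appendix A]{DZ}. Here $a(D/\lambda)$ is the Fourier multiplier with symbol $a(\xi/\lambda)$.

\begin{proposition}\label{p:scm}
After passing to a subsequence, there is a finite positive measure $\mu$ on $\Omega\times\Sph$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\chi\in C_c^\infty(\Omega)$ be real, let $a\in C_c^\infty(\R^2)$ or $a\equiv1$, and let $\phi$ be bounded and continuous on $\R^2$. Then
\[
\int\phi\,|a(D/\lambda_j)(\chi u_j)|^2\,dx\longrightarrow\int\phi(x)\chi(x)^2|a(\omega)|^2\,d\mu(x,\omega).
\]
\item[(ii)] $\mu$ is invariant under $(x,\omega)\mapsto(x,-\omega)$.
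\item[(iii)] If $A$ is a Borel set of points whose trajectories are regular on $[0,t]$ and lie in $\Omega$ at time $t$, then $\mu(\Phi_tA)=\mu(A)$.
\end{enumerate}
\end{proposition}

Sequences with $K_j\to\infty$ are irrelevant for a lower bound. Until the end of Section \ref{s:fronts} we therefore make the following assumption.

\smallskip
\noindent\textbf{Assumption.} The sequence $K_j$ is bounded, and $\mu$ is a measure as in Proposition \ref{p:scm} for the whole sequence $u_j$.

\smallskip
Under this assumption $u_j^2$ converges weakly in $L^2$ to a function $\rho$ with $\int\rho=1$, and $\rho\,dx$ is the projection of $\mu$ on $\Omega$. For a Borel set $I\subset\Sph$, we let $\rho_I\le\rho$ be the density of $\mu(\,\cdot\times I)$. By (ii), $\rho_{-I}=\rho_I$.

If $D\subset\Omega$ is an open disc, (iii) shows that on $D\times\Sph$ one has
\begin{equation}\label{e:product}
d\mu=d\nu_D(\ell)\,dt .
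\end{equation}
Here $\nu_D$ is a Radon measure on the oriented lines $\ell$ meeting $D$, and $dt$ is arc length along $\ell$.

Proposition \ref{p:scm} says nothing about corners or grazing rays. The condition $\rho\in L^2$ takes care of both.

\begin{lemma}\label{l:complete}
The trajectory of $\mu$-almost every point is regular at all times. Hence $\Phi_t$ is defined almost everywhere and preserves $\mu$.
\end{lemma}

\begin{proof}
Let $\tau(z)$ be the supremum of the times $t$ such that the trajectory of $z=(x,\omega)$ is regular on $[0,t]$. Let $N_\varepsilon$ be the set of points within $C\varepsilon$ of a corner or within $C\varepsilon^2$ of $\partial\Omega$, where $C$ is a large constant. Its area is $O(\varepsilon^2)$.

We claim that, for small $\varepsilon$, $\tau(z)\le\varepsilon$ implies $x\in N_\varepsilon$. Let $q_1$ be the first contact with the boundary, so that $|x-q_1|\le\varepsilon$. The claim is clear if $q_1$ is a corner or the contact is tangential. Otherwise there is a second contact $q_2$ with $|q_1-q_2|\le\varepsilon$. Since $\Omega$ is Lipschitz, $q_1$ and $q_2$ are joined by a boundary arc of length $O(\varepsilon)$. If this arc contains a corner, we are done. If not, the segment $q_1q_2$ makes an angle $O(\varepsilon)$ with the wall at $q_1$. So does the incoming ray, and again $x\in N_\varepsilon$.

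By the Cauchy--Schwarz inequality,
\[
\mu\{\tau\le\varepsilon\}\le|N_\varepsilon|^{1/2}\|\rho\|_{L^2(N_\varepsilon)}=o(\varepsilon).
\]
For fixed $t$, the points which are at a regular collision at time $t$ form a null set, by (\ref{e:product}). Apart from these points, $\Phi_t$ maps $\{t<\tau\le t+\varepsilon\}$ into $\{\tau\le\varepsilon\}$ and preserves $\mu$. Thus $\mu\{\tau\le T\}\le(1+T/\varepsilon)\,o(\varepsilon)$, which tends to zero with $\varepsilon$. Negative times follow from (ii).
\end{proof}

The rest of the paper solves three problems in turn.

\smallskip
\noindent(\textbf{P-I}) Express the fourth moment of $u_j$ in terms of $\rho$, the local mass $W_j^r$ and the densities $\rho_I$.

\noindent(\textbf{P-II}) Identify the part of $\mu$ which can lower the fourth moment.

\noindent(\textbf{P-III}) Decide when this part is compatible with the billiard dynamics.

\section{A primer on families of lines and Jacobi fields}\label{s:primer}

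We give the oriented line $\{p\,\omega^\perp+t\,\omega:t\in\R\}$ the coordinates $(\theta,p)$, where $\omega=(\cos\theta,\sin\theta)$ and $\omega^\perp=(-\sin\theta,\cos\theta)$. Balls and the Hausdorff measure $\mathcal H^1$ in the space of lines refer to these coordinates. We use three classical facts.

\smallskip
\noindent(\textbf{F1}) Let $\nu$ be a Radon measure on a plane region. The set of $\ell$ such that
\[
\limsup_{r\to0}\nu(B(\ell,r))/r>0
\]
has $\sigma$-finite $\mathcal H^1$ measure. Any such Borel set is the union of a purely unrectifiable set, an $\mathcal H^1$-null set, and a subset of countably many embedded $C^1$ arcs \cite[Theorems 6.9, 15.6 and 15.21]{Ma}.

\smallskip
\noindent(\textbf{F2}) A purely unrectifiable plane set of finite $\mathcal H^1$ measure has projections of length zero in almost every direction (Besicovitch; see \cite[Theorem 18.1]{Ma}). Consequently, a Borel set of lines which is $\mathcal H^1$-null, or purely unrectifiable with $\sigma$-finite measure, sweeps a set of area zero. Indeed, write the lines locally as $y=ax+b$. The vertical section of their union at $x$ is the image of the set under $(a,b)\mapsto ax+b$, and Fubini's theorem applies.

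\smallskip
\noindent(\textbf{F3}) A $C^1$ family of lines $s\mapsto(\theta(s),p(s))$ has transversal displacement
\[
J(t)=\dot p+t\,\dot\theta ,
\]
and $|J|$ is the Jacobian of $(s,t)\mapsto p\,\omega^\perp+t\,\omega$. Following the family through regular collisions gives a \textsl{Jacobi field} along the trajectory. With a suitable choice of normal after each collision, $J$ is continuous and is affine between collisions. At a collision with angle of incidence $\varphi\in(-\pi/2,\pi/2)$ it obeys the mirror equation
\begin{equation}\label{e:mirror}
J'(t+)-J'(t-)=-\frac{2\kappa}{\cos\varphi}\,J(t).
\end{equation}
See \cite[Ch.~3]{CM}, where the opposite sign convention is used for $\kappa$.

\smallskip
We shall also need to control the pairs of lines which cross at a small angle. Let $\psi_\delta$ be the indicator of $B(0,\delta)$ divided by its area. Given a disc $D\subset\Omega$, let $g_\ell^\delta$ be the convolution of $\psi_\delta$ with arc length on $\ell\cap D$. Then $g_\ell^\delta\le C/\delta$, this function vanishes at distance greater than $\delta$ from $\ell$, and
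\begin{equation}\label{e:tubes}
\int g_\ell^\delta\,g_{\ell'}^\delta\,dx\le\min\Big(\frac C\delta,\ \frac1{|\sin(\theta-\theta')|}\Big).
\end{equation}
If the lines cross transversally at a point of $D$, the integral equals $1/|\sin(\theta-\theta')|$ for small $\delta$.

\begin{lemma}\label{l:cross}
Let $X_D$ be the set of pairs of lines which cross transversally in $D$. Then
\[
\iint_{X_D}\frac{d\nu_D(\ell)\,d\nu_D(\ell')}{|\sin(\theta-\theta')|}\le\int_D\rho^2 .
\]
\end{lemma}

\begin{proof}
By (\ref{e:product}), $\psi_\delta*(\rho\mathbf 1_D)=\int g_\ell^\delta\,d\nu_D(\ell)$. The squared $L^2$ norm of the left side is at most $\int_D\rho^2$. Expand the square on the right side and apply Fatou's lemma.
\end{proof}

\section{High-frequency fourth moments: bounds in terms of angular densities}\label{s:fourth}

This section solves (\textbf{P-I}), and makes no use of the dynamics. Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, and set
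\[
E_j(r)=\int\chi^4u_j^4-3\int\chi^4\rho^2-\frac32\int\chi^4\,(W_j^r-\rho)^2 .
\]
The presence of privileged directions is measured by
\begin{equation}\label{e:Lambda}
\Lambda(\chi)=\limsup_{M\to\infty}\ \sup\ \sum_{k=1}^M\int\chi^4\,(2\rho_{I_k})^2 ,
\end{equation}
where the supremum is over all choices of $M$ consecutive open arcs $I_1,\dots,I_M$ of length $\pi/M$.

\begin{theorem}\label{t:expansion}
\begin{enumerate}
\item For all admissible radii, $\displaystyle\liminf_{j\to\infty}E_j(r_j)\ge-\tfrac32\Lambda(\chi)$.
\item For every fixed $R>0$, $\displaystyle\limsup_{j\to\infty}E_j(R/\lambda_j)\le0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We drop the index $j$, and write $\|\cdot\|$ for the norm of $L^2(\R^2)$ and $\langle s\rangle=1+|s|$.

\smallskip
\noindent\textit{Step 1: localization near the circle.} Let $f=\chi u$. Since $(\Delta+\lambda^2)u=0$, the function $(\Delta+\lambda^2)^Nf$ is a combination of derivatives of $u$ of order at most $N$, with fixed coefficients in $C_c^\infty(\Omega)$. Interior elliptic estimates bound its norm by $C_N\lambda^N$. As $\big||\xi|^2-\lambda^2\big|\ge\lambda\big||\xi|-\lambda\big|$, we obtain
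\begin{equation}\label{e:shell}
\big\|\langle|\xi|-\lambda\rangle^N\widehat f\,\big\|\le C_N\qquad(N\ge0).
\end{equation}
Restricting $\widehat f$ to $\big||\xi|-\lambda\big|\le\lambda^{1/2}$ therefore changes $f$ by less than any power of $1/\lambda$, in $L^2$ and in $L^\infty$. This affects none of the limits below, and from now on $f$ denotes the truncated function. It is still real.

\smallskip
\noindent\textit{Step 2: opening gaps.} Fix integers $M\ge4$ and $n\ge1$. Let $\omega_i$, $i\in\mathbb Z/2Mn\mathbb Z$, be equally spaced points of $\Sph$ in cyclic order. Choose a radial $b\in C_c^\infty(B(0,2))$ with $0\le b\le1$ and $b=1$ on $B(0,1)$, and put
\[
b_i(\xi)=b\big(10Mn(\xi-\omega_i)\big).
\]
These symbols have disjoint supports, and their convolution kernels all have the same $L^1$ norm, which depends only on $b$. The map $f\mapsto(b_i(D/\lambda)f)_i$ is thus bounded from $L^2$ to $\ell^2L^2$ and from $L^\infty$ to $\ell^\infty L^\infty$. By interpolation,
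\[
\sum_i\|b_i(D/\lambda)f\|_{L^4}^4\le C\|f\|_{L^4}^4,
\]
with $C$ independent of $M$, $n$ and $\lambda$.

Some residue class of $i$ modulo $n$ contributes at most $1/n$ of this sum. Splitting the sequence into at most $n$ subsequences, we may suppose that the class does not depend on $j$. Let $\tilde b$ be the sum of the $2M$ symbols in this class. It is even, so $F=f-\tilde b(D/\lambda)f$ is real, and
\begin{equation}\label{e:eta}
\|f-F\|_{L^4}\le\eta:=C'M^{3/4}n^{-1/4}.
\end{equation}
Here $C'$ depends only on the bound for $K_j$. We always take $n$ so large that $\eta\le1$.

The $2M$ chosen points cut the circle into open arcs $\pm I_1,\dots,\pm I_M$ of length $\pi/M$, with $I_1,\dots,I_M$ consecutive. The symbol $1-\tilde b$ vanishes near their endpoints. For large $j$ it follows that
\[
F=\sum_{k=1}^M(f_k+\overline{f_k}),\qquad f_k=a_k(D/\lambda)f .
\]
Here $a_k\in C_c^\infty(\R^2)$ does not depend on $j$, satisfies $0\le a_k\le1$, and is supported in the cone over a compact arc $A_k\subset I_k$.

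Put $e_k=2|f_k|^2$ and $e=\sum_ke_k$. Each $f_k$ is bounded in $L^4$. By Proposition \ref{p:scm}(i), $e_k$ converges weakly in $L^2$ to a function $\sigma_k$ with
\begin{equation}\label{e:sigmak}
0\le\sigma_k\le2\chi^2\rho_{I_k}.
\end{equation}
Write $\sigma=\sum_k\sigma_k$ and $F^2=e+w$. The function $w$ is a sum of products of two factors, taken among the $f_k$ and $\overline{f_k}$, which are not conjugate to each other. The compact arcs $\pm A_k$ are disjoint, so $\widehat w$ is supported in $|\zeta|\ge c\lambda$, with $c=c(M,n)>0$. In particular $w\to0$ weakly in $L^2$, and $F^2\to\sigma$ weakly. Since $f^2\to\chi^2\rho$ weakly, (\ref{e:eta}) gives
\begin{equation}\label{e:close}
\|f^2-F^2\|=O(\eta),\qquad\|\sigma-\chi^2\rho\|=O(\eta).
\end{equation}
The constants here do not depend on $M$ or $n$.

\smallskip
\noindent\textit{Step 3: only pairings survive.} Take four factors among the $f_k$ and $\overline{f_k}$, and suppose that, for infinitely many $j$, their Fourier supports contain four vectors with zero sum. Dividing by $\lambda$ and passing to the limit, we find four unit vectors with zero sum in the corresponding arcs $\pm A_k$. Such vectors form two opposite pairs. Hence the four factors are $f_k,\overline{f_k},f_l,\overline{f_l}$ in some order.

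For large $j$ this has two consequences. The functions $e$ and $w$ have disjoint Fourier supports, and
\begin{equation}\label{e:pairings}
\int F^4=6\sum_k\int|f_k|^4+12\sum_{k\ne l}\int|f_k|^2|f_l|^2
=\frac32\|e\|^2+\frac32\sum_{k\ne l}\int e_ke_l .
\end{equation}
In particular $\|e\|$ and $\|w\|$ are at most $\|F^2\|$, which is bounded independently of $M$ and $n$.

\smallskip
\noindent\textit{Step 4: transversal waves decorrelate.} We claim that
\begin{equation}\label{e:decor}
\int e_ke_l\longrightarrow\int\sigma_k\sigma_l\qquad(k\ne l).
\end{equation}
Up to a constant factor, $\widehat{e_k}(\zeta)=\int\widehat{f_k}(\xi+\zeta)\,\overline{\widehat{f_k}(\xi)}\,d\xi$. On the support of the integrand,
\[
|\xi+\zeta|-|\xi|=\zeta\cdot v,\qquad v=\frac{(\xi+\zeta)+\xi}{|\xi+\zeta|+|\xi|},
\]
and $v$ belongs to the convex hull of $A_k$. Let $d_k(\zeta)$ be the minimum of $|\zeta\cdot v|$ over that convex hull. On the same support,
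\[
\langle d_k(\zeta)\rangle\le\langle|\xi+\zeta|-\lambda\rangle\,\langle|\xi|-\lambda\rangle .
\]
By (\ref{e:shell}) and the Cauchy--Schwarz inequality, $|\widehat{e_k}(\zeta)|\le C\langle d_k(\zeta)\rangle^{-3}$, uniformly in $j$.

For $k\neq l$, no vector in the convex hull of $A_k$ is parallel to a vector in the convex hull of $A_l$. By compactness, $d_k(\zeta)+d_l(\zeta)\ge c'|\zeta|$ for some $c'>0$. Thus $|\widehat{e_k}\,\widehat{e_l}|\le C\langle|\zeta|\rangle^{-3}$, which is integrable. By Proposition \ref{p:scm}(i), $\widehat{e_k}\to\widehat{\sigma_k}$ pointwise. Plancherel's theorem and dominated convergence now give (\ref{e:decor}).

By weak convergence, $\|e\|^2=\|\sigma\|^2+\|e-\sigma\|^2+o(1)$. Combining this with (\ref{e:eta}) and (\ref{e:close})--(\ref{e:decor}), we arrive at
\begin{equation}\label{e:identity}
\int\chi^4u^4=3\int\chi^4\rho^2-\frac32\sum_k\|\sigma_k\|^2+\frac32\|e-\sigma\|^2+O(\eta)+o(1).
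\end{equation}

\smallskip
\noindent\textit{Step 5: comparison with the local mass.} Let $\mathcal A$ denote averaging over discs of radius $r=r_j\to0$. It is a contraction on $L^2$ which tends strongly to the identity. Also $\|\mathcal A(\chi^2u^2)-\chi^2W^r\|\to0$, because $\chi^2$ is Lipschitz. By (\ref{e:close}),
\begin{equation}\label{e:W}
\|\chi^2(W^r-\rho)\|=\|\mathcal Ae+\mathcal Aw-\sigma\|+O(\eta)+o(1).
\end{equation}

Suppose first that $\lambda r\to\infty$. The symbol of $\mathcal A$ tends to zero uniformly on $|\zeta|\ge c\lambda$, so $\|\mathcal Aw\|\to0$. The right side of (\ref{e:W}) is then at most $\|e-\sigma\|+O(\eta)+o(1)$. From (\ref{e:identity}) and (\ref{e:sigmak}),
\[
E_j(r_j)\ge-\frac32\sum_k\int\chi^4(2\rho_{I_k})^2-O(\eta)-o(1).
\]
Bound the sum by the supremum in (\ref{e:Lambda}). Letting $j$, then $n$, then $M$ tend to infinity proves Part 1.

Suppose next that $r=R/\lambda$. The functions $\mathcal Ae$ and $\mathcal Aw$ are orthogonal, and $\int\sigma\,\mathcal Aw\to0$. Hence
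\[
\|\mathcal Ae+\mathcal Aw-\sigma\|^2\ge\|\mathcal Ae-\sigma\|^2-o(1).
\]
For large $j$, $\widehat e$ is supported in $|\zeta|\le4\lambda/M$, so $\|\mathcal Ae-e\|\le(4R/M)\|e\|$. Therefore
\[
\|e-\sigma\|\le\|\chi^2(W^r-\rho)\|+O(\eta+R/M)+o(1).
\]
Insert this in (\ref{e:identity}), discard the negative term, and take the same limits. This proves Part 2.
\end{proof}

\noindent\textbf{Remark.} If $\Lambda(\chi)=0$, the theorem says that the fourth moment is three times the squared density, as for a Gaussian field, plus a nonnegative excess due to fluctuations at small scales. A deficit can only come from directions which carry a positive fraction of the energy at a given point.

\section{Privileged directions: wave fronts and Jacobi fields}\label{s:fronts}

Using balls in the three-dimensional space $\Omega\times\Sph$, define
\[
Z=\Big\{z:\ \limsup_{r\to0}\mu(B(z,r))/r^2>0\Big\}.
\]
By (\ref{e:product}), a point of $D\times\Sph$ belongs to $Z$ exactly when its line $\ell$ satisfies $\limsup\nu_D(B(\ell,r))/r>0$. We call $\mu^{\rm f}=\mu|_Z$ the \textsl{front part} of $\mu$, and $\mu^{\rm d}=\mu-\mu^{\rm f}$ the \textsl{diffuse part}. We write $\beta\le\rho$ for the density of the projection of $\mu^{\rm f}$.

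Near a regular trajectory, $\Phi_t$ is a diffeomorphism preserving $\mu$, so it preserves $Z$. By Lemma \ref{l:complete}, $\mu^{\rm f}$ is a finite invariant measure. It is also invariant under $\omega\mapsto-\omega$.

\subsection{The diffuse part}

The next result solves (\textbf{P-II}).

\begin{proposition}\label{p:diffuse}
For every $\chi$ as above, $\Lambda(\chi)\le\int\chi^4\beta^2$.
\end{proposition}

\begin{proof}
Write $\rho_I=\rho_I^{\rm f}+\rho_I^{\rm d}$. The nonnegative functions $2\rho_{I_k}^{\rm f}=\rho^{\rm f}_{I_k\cup-I_k}$ have sum at most $\beta$, so the sum of their squares is at most $\beta^2$. Cover the support of $\chi$ by finitely many discs $D'$, each with closure in a disc $D\subset\Omega$. By the triangle inequality, it is enough to prove that
\begin{equation}\label{e:goal}
\sum_I\int_{D'}(\rho^{\rm d}_I)^2\longrightarrow0\qquad\text{as }\varepsilon\to0,
\end{equation}
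uniformly over finite families of disjoint arcs $I$ of length at most $\varepsilon$.

Only the lines meeting $\overline{D'}$ matter. They form a compact set $L$, of finite $\nu_D$ measure. Fix $\alpha>0$, and let $L(r_0)$ be the set of $\ell\in L$ outside $Z$ such that
\[
\nu_D(B(\ell,r))\le\alpha r\qquad\text{for all }r<r_0 .
\]
As $r_0\downarrow0$, these sets exhaust the lines of $L$ outside $Z$. The density $\rho''\le\rho$ produced by the remaining diffuse lines then decreases to zero almost everywhere in $D'$, hence in $L^2(D')$. Since $\sum_I(\rho''_I)^2\le(\rho'')^2$, we may fix $r_0$ so that these lines contribute at most $\alpha$ to (\ref{e:goal}).

Let $\nu'$ be the restriction of $\nu_D$ to $L(r_0)$, and let $\rho'_I$ be the corresponding densities. Mollifying with $\psi_\delta$ gives
\[
\sum_I\int_{D'}(\rho'_I)^2\le\liminf_{\delta\to0}\iint_{|\theta-\theta'|\le\varepsilon}\Big(\int_{D'}g_\ell^\delta g_{\ell'}^\delta\,dx\Big)\,d\nu'(\ell)\,d\nu'(\ell').
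\]
Take $\varepsilon\le1$. If the inner integral is nonzero, some point of $D'$ lies within $\delta$ of both lines. Then either the lines cross transversally in $D$, or $|\theta-\theta'|\le C\delta$. In the second case $\ell'\in B(\ell,C\delta)$, with a constant depending only on the two discs.

By (\ref{e:tubes}), the pairs of the second kind contribute at most
\[
\frac C\delta\int\nu_D(B(\ell,C\delta))\,d\nu'(\ell)\le C\alpha\,\nu_D(L)
\]
for small $\delta$. The pairs of the first kind contribute at most
\[
\iint_{X_D\cap\{|\theta-\theta'|\le\varepsilon\}}\frac{d\nu_D(\ell)\,d\nu_D(\ell')}{|\sin(\theta-\theta')|}.
\]
This tends to zero with $\varepsilon$, by Lemma \ref{l:cross} and dominated convergence. Since $\alpha$ is arbitrary, (\ref{e:goal}) follows.
\end{proof}

\subsection{The front part}

We now show that $\mu^{\rm f}$ consists of wave fronts which never focus.

\begin{proposition}\label{p:jacobi}
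One can attach to $\mu^{\rm f}$-almost every $z$, in a measurable way, a Jacobi field $J_z$ along its trajectory, defined up to sign, such that:
\begin{enumerate}
\item for each $t$ and almost every $z$, $J_{\Phi_tz}=\pm J_z(t+\cdot)$;
\item for almost every $z$, $J_z(t)\ne0$ for all $t\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a disc $D\subset\Omega$, and let $\nu^{\rm f}$ be the restriction of $\nu_D$ to the lines of $Z$. The projection of $\mu$ is absolutely continuous. Hence a set of lines which sweeps zero area is $\nu_D$-null. By (\textbf{F1}) and (\textbf{F2}), $\nu^{\rm f}$ is carried by countably many $C^1$ arcs and is absolutely continuous with respect to $\mathcal H^1$. We can therefore write
\begin{equation}\label{e:param}
\nu^{\rm f}=\sum_m(\gamma_m)_*\big(w_m(s)\,ds\big).
\end{equation}
Here the $\gamma_m=(\theta_m,p_m)$ are injective $C^1$ curves with nonzero velocity, the $w_m$ are nonnegative Borel functions, and the sets $\gamma_m(\{w_m>0\})$ are disjoint.

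To the line $\ell=\gamma_m(s)$ with $w_m(s)>0$, attach the tangent vector
\[
v(\ell)=\dot\gamma_m(s)/w_m(s).
\]
Up to sign and a $\nu^{\rm f}$-null set, $v$ does not depend on the representation (\ref{e:param}). Indeed, two $C^1$ arcs have the same tangent at $\mathcal H^1$-almost every common point, and $1/|v|$ is the density of $\nu^{\rm f}$ with respect to $\mathcal H^1$. For the same reason, overlapping discs give the same vector. For $z$ on $\ell$, let $J_z$ be the Jacobi field generated by $v(\ell)$, with time measured from $z$.

Near a regular trajectory, $\Phi_t$ induces a diffeomorphism $T$ between open sets of lines, and $T$ preserves the measures $\nu^{\rm f}$. The curves $T\circ\gamma_m$, with the same weights, then give a representation of the form (\ref{e:param}) at the other end. By uniqueness, $dT\,v(\ell)=\pm v(T\ell)$ almost everywhere. Countably many such open sets cover the regular trajectories, and Part 1 follows.

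For Part 2, put $m(z)=|J_z(0)|$. At the point of $\gamma_i(s)$ with parameter $t$,
\[
m=|\dot p_i+t\dot\theta_i|/w_i .
\]
For each $s$, this vanishes for at most one $t$. By (\textbf{F3}) and the area formula, for almost every $x\in D$,
\[
\beta(x)=\sum\frac1m,
\]
where the sum is over the triples $(i,s,t)$ with $w_i(s)>0$ that are mapped to $x$. Thus $\beta^2\ge\sum m^{-2}$. Applying the area formula again, we get for every Borel set $G\subset D$
\[
\int_G\beta^2\ge\int_{G\times\Sph}\frac{d\mu^{\rm f}}m .
\]
Partitioning $\Omega$ into countably many such sets gives $\int m^{-1}d\mu^{\rm f}\le\int\rho^2<\infty$.

By invariance, Part 1 and Fubini's theorem, almost every $z$ satisfies
\[
\int_{-T}^T\frac{dt}{|J_z(t)|}<\infty\qquad\text{for all }T .
\]
A continuous, piecewise affine function with this property has no zero.
\end{proof}

The answer to (\textbf{P-III}) now follows from the mirror equation.

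\begin{proposition}\label{p:flat}
If the table has curvature of one sign, then $\mu^{\rm f}$ is carried by $\mathcal F$. In particular $\beta=0$ almost everywhere outside $\Omega_\flat$, and $\beta=0$ if $\mu(\mathcal F)=0$.
\end{proposition}

\begin{proof}
Choose the sign of $J_z$ so that it is positive, and let $q(z)=J_z'(0)$. For each $t$, one has $q(\Phi_tz)=J_z'(t)$ almost everywhere. By (\ref{e:mirror}), $J_z'$ is nonincreasing in time if $\kappa\ge0$, and nondecreasing if $\kappa\le0$. Thus the bounded function
\[
\arctan(q\circ\Phi_t)-\arctan q
\]
has a fixed sign. Its integral with respect to the finite invariant measure $\mu^{\rm f}$ is zero, so it vanishes almost everywhere.

For almost every $z$, the monotone function $J_z'$ therefore takes the same value at all integer times, and so it is constant. All the jumps in (\ref{e:mirror}) vanish. Since $J_z>0$, this forces $\kappa=0$ at every collision.
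\end{proof}

\section{Application: curved and flat walls}\label{s:appl}

We first remove the cutoff $\chi$.

\begin{proposition}\label{p:global}
Under the Assumption, in any table and for all admissible radii,
\[
\liminf_{j\to\infty}\Big\{\int_\Omega u_j^4-\int_\Omega(W_j^{r_j}-\rho)^2\Big\}\ge3\int_\Omega\rho^2-\frac32\int_\Omega\beta^2 .
\]
\end{proposition}

\begin{proof}
Write $W_j=W_j^{r_j}$, and note that $W_j\to\rho$ weakly in $L^2(\R^2)$. Theorem \ref{t:expansion} and Proposition \ref{p:diffuse} give
\begin{equation}\label{e:local}
\int\chi^4u_j^4\ge\int\chi^4\Big(3\rho^2-\frac32\beta^2\Big)+\int\chi^4(W_j-\rho)^2-o(1).
\end{equation}
By Jensen's inequality and the uniform continuity of $\chi$, and then by weak convergence,
\[
\int(1-\chi^4)u_j^4\ge\int(1-\chi^4)W_j^2-o(1)\ge\int(1-\chi^4)(W_j-\rho)^2-o(1).
\]
Add the two inequalities, and let $\chi$ increase to $\mathbf 1_\Omega$.
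\end{proof}

From now on the Assumption is no longer in force.

\subsection{The curved case}

\begin{theorem}\label{t:main}
Let $\Omega$ be a table with curvature of one sign and $|\Omega_\flat|=0$. Every sequence of real normalized Dirichlet eigenfunctions with $\lambda_j\to\infty$ satisfies
\[
\liminf_{j\to\infty}\ |\Omega|\int_\Omega u_j^4\ \ge\ 3 .
\]
If $K_j$ is bounded, then for all admissible radii
\begin{equation}\label{e:KV}
\liminf_{j\to\infty}\big(K_j-V_j(r_j)\big)\ge3 .
\end{equation}
\end{theorem}

\begin{proof}
The first claim follows from the second, applied to any subsequence on which $K_j$ is bounded. To prove (\ref{e:KV}), pass to a subsequence which realizes the lower limit and satisfies the Assumption. By Proposition \ref{p:flat}, $\beta=0$. Put
\[
S=|\Omega|\int_\Omega(\rho-|\Omega|^{-1})^2=|\Omega|\int_\Omega\rho^2-1 .
\]
By weak convergence,
\[
V_j(r_j)=|\Omega|\int_\Omega(W_j^{r_j}-\rho)^2+S+o(1).
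\]
Proposition \ref{p:global} now gives $\liminf(K_j-V_j(r_j))\ge3(1+S)-S\ge3$.
\end{proof}

The hypothesis holds if $\kappa<0$ on all walls, or if $\kappa>0$ on all walls. It holds for Sinai tables with finite horizon, where $\kappa\le0$ and every trajectory meets a wall with $\kappa<0$. It also holds for convex domains with real-analytic boundary, since their curvature has finitely many zeros.

\begin{corollary}\label{c:iff}
Let $\Omega$ be as in Theorem \ref{t:main}, and suppose that $K_j$ is bounded. The following conditions are equivalent.
\begin{enumerate}
\item[(\textbf{A})] $K_j\to3$.
\item[(\textbf{B})] $V_j(r_j)\to0$ for all admissible radii, and
\[
\lim_{\delta\to0}\ \limsup_{j\to\infty}\int_{\dist(x,\partial\Omega)<\delta}u_j^4=0 .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (\textbf{A}). Then $V_j(r_j)\to0$ by (\ref{e:KV}), so every weak limit $\rho$ equals $1/|\Omega|$. By (\ref{e:local}),
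\[
\liminf_j\int\chi^4u_j^4\ge3|\Omega|^{-2}\int\chi^4 .
\]
Subtracting this from $\int u_j^4\to3/|\Omega|$ and letting $\chi$ increase to $\mathbf 1_\Omega$ gives the condition at the boundary.

Assume (\textbf{B}), and pass to a subsequence which realizes $\limsup K_j$ and satisfies the Assumption. Again $\rho=1/|\Omega|$. Moreover
\[
\lim_{R\to\infty}\limsup_{j\to\infty}V_j(R/\lambda_j)=0,
\]
since otherwise a diagonal choice would give admissible radii contradicting (\textbf{B}). Part 2 of Theorem \ref{t:expansion} yields
\[
\limsup_j\int\chi^4u_j^4\le3|\Omega|^{-2}\int\chi^4 .
\]
The condition at the boundary then gives $\limsup K_j\le3$, and Theorem \ref{t:main} completes the proof.
\end{proof}

\subsection{Tables with flat trajectories}

\begin{theorem}\label{t:flat}
Let $\Omega$ be a table with curvature of one sign. Every sequence of real normalized Dirichlet eigenfunctions with $\lambda_j\to\infty$ satisfies
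\[
\liminf_{j\to\infty}K_j\ge\frac{3\,|\Omega|}{|\Omega|+|\Omega_\flat|}.
\]
If all the semiclassical measures of the sequence vanish on $\mathcal F$, then the conclusions of Theorem \ref{t:main} and Corollary \ref{c:iff} hold for this sequence.
\end{theorem}

\begin{proof}
The second claim holds because the hypothesis $|\Omega_\flat|=0$ was used only to obtain $\beta=0$. For the first, we may work under the Assumption. Since $\beta\le\rho\,\mathbf 1_{\Omega_\flat}$, Proposition \ref{p:global} gives
\[
\liminf_j\int u_j^4\ge Q:=\frac32\int_{\Omega_\flat}\rho^2+3\int_{\Omega\setminus\Omega_\flat}\rho^2 .
\]
By the Cauchy--Schwarz inequality,
\[
1=\Big(\int\rho\Big)^2\le Q\Big(\frac23|\Omega_\flat|+\frac13|\Omega\setminus\Omega_\flat|\Big)=\frac Q3\big(|\Omega|+|\Omega_\flat|\big).\qedhere
\]
\end{proof}

\noindent\textbf{Remarks.} (\textbf{1}) (\textit{The stadium}) Here $\mathcal F$ consists of the bouncing ball orbits, and $\Omega_\flat$ is the central rectangle. Any sequence with $\liminf K_j<3$ must have a semiclassical measure which charges these orbits. By quantum ergodicity \cite{GL}, $\liminf K_j\ge3$ along a subsequence of density one of any real orthonormal eigenbasis.

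\smallskip
(\textbf{2}) (\textit{Flat trajectories cannot be ignored}) In the unit square, the eigenfunctions $2\sin(\pi x)\sin(j\pi y)$ have $K_j=9/4$. For them $\rho=\beta=2\sin^2(\pi x)$, and Proposition \ref{p:global} is an equality.

\smallskip
(\textbf{3}) (\textit{The sign condition cannot be dropped}) The annulus $1<|x|<2$ has nowhere vanishing curvature. Its radial eigenfunctions are uniformly asymptotic to $(\pi|x|)^{-1/2}\sin(j\pi(|x|-1))$, so that
\[
K_j\to\frac94\log2<3 .
\]
The concentric circles form an invariant front which never focuses. Propositions \ref{p:jacobi} and \ref{p:global} hold in every table, and they show that such fronts are the only possible cause of a deficit.

\end{document}
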